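\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\LL{\mathcal{L}}
\def\ZZ{\mathcal{Z}}
\def\SS{\mathcal{S}}
\def\F{\mathfrak{F}}
\def\En{\mathsf{E}}
\def\GG{\mathsf{G}}
\def\RR{\mathsf{R}}

\title{Product-form fibres and Fourier frames of self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It was recently proved that two-digit Cantor measures of odd base carry no Fourier frame, which answered a question of Strichartz. In this paper, we settle the same question for every equal-weight self-similar measure $\mu_{N,\D}$ on the line with integer base and integer digits. Our main result is that a Fourier frame exists if and only if a finite system of matrix inequalities, attached to the product-form decompositions of the fibres of the attractor over $\R/\Z$, has a solution. In particular, the problem is decidable. As a consequence, a Hadamard triple or a product-form Hadamard triple still generates a measure with a Fourier frame when only one column of its matrix is required to be orthogonal to the others. Finally, we show that frames and orthonormal bases exist for the same digit sets when $N$ is a prime power, whereas the measure with base $30$ and digits $\{0,1,7,13,19,20\}$ has a Fourier frame and is not spectral.
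\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a compactly supported Borel probability measure on $\R$. Write $e(x)=e^{2\pi i x}$, $e_t(x)=e(tx)$ and $\widehat f(t)=\int f e_{-t}\,d\mu$. A positive Borel measure $\nu$ on $\R$ is called a {\it frame measure} for $\mu$ if there are $0<A\le B<\infty$ such that
\begin{equation}\label{frame}
A\|f\|^2\le\int|\widehat f(t)|^2\,d\nu(t)\le B\|f\|^2,\quad \forall f\in L^2(\mu).
\end{equation}
When $\nu$ is the counting measure on a set $\Lambda$, the system $\{e_\lambda:\lambda\in\Lambda\}$ is a {\it Fourier frame}. If some such system is an orthonormal basis, $\mu$ is a {\it spectral measure}.

\medskip

Every set of finite positive Lebesgue measure has a Fourier frame \cite{NOU}. For singular measures much less is known, even in the most classical family. Let $N\ge2$ be an integer and let $\D\subset\Z$ have $q\ge2$ elements. The {\it self-similar measure} $\mu_{N,\D}$ is the law of $\sum_{j\ge1}d_jN^{-j}$, where the $d_j$ are independent and uniform on $\D$. Its support is the {\it attractor} $K$. Jorgensen and Pedersen \cite{JP} showed that $\mu_{4,\{0,2\}}$ is spectral and that the middle-third Cantor measure is not. The positive result was extended by {\L}aba and Wang \cite{LW}, and to higher dimensions in \cite{DHL}, through the following notion.

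\begin{Def}
For finite sets $\D,\LL\subset\Z$, we call $(N,\D,\LL)$ a {\it Hadamard triple} if the matrix $(e(d\ell/N))_{d\in\D,\ell\in\LL}$ is square and has mutually orthogonal columns.
\end{Def}

An and Lai \cite{AL} then found that the factors of a Hadamard triple can be placed at different scales. The resulting {\it product-form} digit sets, such as $\bigcup_{a\in\A}(a+N\B_a)$, still generate spectral measures.

\subsection{Fourier frames of self-similar measures.} Strichartz \cite{S00} asked whether the middle-third Cantor measure has a Fourier frame. This led to the general problem, discussed in \cite{DHL,DLW}:
\begin{quote}
{\it Which measures $\mu_{N,\D}$ admit a Fourier frame? Can a non-spectral one do so?}
\end{quote}
Non-spectral singular measures with Fourier frames were constructed in \cite{HLL,LaiW}, but they are not of the form $\mu_{N,\D}$. Frame measures were introduced in \cite{DHW}, and weighted Parseval frames were built in \cite{PW,DR} from matrices satisfying an exact isometry condition. In the negative direction, Dutkay and Lai \cite{DL} showed that a frame forces a uniformity of the measure. De Dios Pont, Liehr and Taylor \cite{DLT} recently answered Strichartz's question negatively for all odd bases. Related non-existence theorems for two digits and for consecutive digits are in \cite{FSW,FW}; see also \cite{WT,W} for recent work on frame measures and entropy. To our knowledge, no criterion for general $\D$ was available, and every $\mu_{N,\D}$ known to have a Fourier frame was spectral.

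\begin{example}\label{ex30}
Let $N=30$, $\D=\{0,1,7,13,19,20\}$ and $\zeta=e(1/30)$. Then
$$
\zeta^5\sum_{d\in\D}\zeta^d=(\zeta^5+\zeta^{25})+(\zeta^6+\zeta^{12}+\zeta^{18}+\zeta^{24})=1-1=0 .
$$
This is the well-known minimal vanishing sum of six roots of unity (see \cite{LL}). The set $\D$ belongs to no Hadamard triple with base $30$. We will see that this one relation is nevertheless enough to produce a Fourier frame.
\end{example}

\subsection{Overview of the paper.} The purpose of this paper is to solve the problem above for all $N$ and $\D$. Our starting point is the key idea of \cite{AL}. Integer frequencies see only the measure folded modulo $1$. For a product-form they satisfy a Parseval identity whose right-hand side is an average over the fibres $\B_a$, and finitely many shifts then undo the folding. We apply this to an arbitrary digit set, with the fibres of $K$ over $\R/\Z$ in place of the $\B_a$. The outcome is as follows.

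\begin{enumerate}
\item We characterize the measures $\mu_{N,\D}$ with a Fourier frame by a finite, decidable condition (Theorem \ref{main}). No separation or congruence assumption is made on $\D$.
\item We give a sufficient condition and a necessary condition in terms of linear algebra alone (Theorems \ref{thm_pointed} and \ref{thm_nec}). The latter contains the non-existence of frames for odd bases, and for consecutive digits whose number does not divide $N$.
\item We show that a frame forces spectrality when $N$ is a prime power, and that it does not in Example \ref{ex30} (Theorem \ref{thm_ex}).
\end{enumerate}

\section{Setup and Main Results}

Translating and rescaling $\D$ does not affect the problem. We may therefore assume that $\D$ is {\it normalized}, meaning that $\min\D=0$ and $\gcd\D$ divides a power of $N$. Then $K\subset[0,\Delta]$ with $\Delta=\max\D/(N-1)$. We write $\mu=\mu_{N,\D}$ and
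$$
\D_0=\{0\},\qquad \D_n=\D+N\D+\dots+N^{n-1}\D .
$$
There are {\it no exact overlaps} if $\#\D_n=q^n$ for all $n$. In that case $\mu=H|_K$, where $H$ is the Hausdorff measure of dimension $\log q/\log N$, scaled so that $H(K)=1$ (Lemma \ref{overlap}). Functions on $K$ are extended by zero.

For a finitely supported function $\varphi$ on $\Z$, put $\widehat\varphi(s)=\sum_b\varphi(b)e(-bs)$. For a finite set $\A$, put $M_\A(s)=\frac1{\#\A}\sum_{a\in\A}e(-as)$, and let $M=M_\D$. The finite set of {\it $N$-adic zeros} is
$$
\ZZ=\{z\in[0,1)\cap\Z[1/N]:M(z)=0\}.
$$
We fix $r\ge1$ with $N^r\ZZ\subset\Z$.

\subsection{Product-form fibres.} Assume that there are no exact overlaps. The {\it fibre} of $K$ over $y\in[0,1)$ is $\C(y)=\{k\in\Z:y+k\in K\}$. Let $\F$ be the finite family of non-empty sets which occur as $\C(y)$ for a set of $y$ of positive $H$-measure, with translates identified. For $\C\in\F$ the sums $\C\oplus\D_j$ are direct, and
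\begin{equation}\label{pf}
\C\oplus\D=\bigcup_{l=0}^{N-1}(l+N\C_l),\qquad \C_l\in\F\cup\{\emptyset\}
\end{equation}
(see Subsection \ref{red}). Thus each fibre produces a product-form whose factors are again fibres. A function $\varphi$ on $\C\oplus\D_r$ gives rise to the functions
$$
\varphi_l(b)=\varphi(l+Nb)\ \text{ on }\C_l\oplus\D_{r-1},\qquad
\varphi^\flat(b)=\frac1q\sum_{d\in\D}\varphi(b+N^{r-1}d)\ \text{ on }\C\oplus\D_{r-1}.
$$

\begin{Def}\label{pair}
We say that $(N,\D)$ is a {\it product-form frame pair} if there are no exact overlaps, and there exist $c>0$ and Hermitian forms $X_\C$ on $\ell^2(\C\oplus\D_{r-1})$, $\C\in\F$, with the following properties (here $X_\emptyset=0$).
\begin{enumerate}
\item[(a)] $X_\C(\psi)\le0$ whenever $\psi(k+w)$, $k\in\C$, is independent of $w\in\D_{r-1}$.
\item[(b)] For all $\C\in\F$ and $\varphi\in\ell^2(\C\oplus\D_r)$,
$$
\sum_{z\in\ZZ}|\widehat\varphi(z)|^2+\frac1q\sum_{l=0}^{N-1}X_{\C_l}(\varphi_l)-X_\C(\varphi^\flat)\ \ge\ c\left(\|\varphi\|^2-q\|\varphi^\flat\|^2\right).
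$$
\end{enumerate}
\end{Def}

This is a finite system of linear matrix inequalities. Its analytic counterpart involves the energy
$$
\En(f)=\sum_{j\ge1}\sum_{z\in\ZZ}q^{-2j}\int_{[0,1)}\Big|\sum_{b\in\Z}f\Big(\frac{y+b}{N^j}\Big)e(-bz)\Big|^2dH(y),
$$
which measures $\widehat f$ on the progressions $N^j(z+\Z)$, where $\widehat\mu$ vanishes.

\begin{theorem}\label{main}
Let $\D$ be normalized. The following are equivalent.
\begin{enumerate}
\item[(i)] $\mu_{N,\D}$ admits a Fourier frame.
\item[(ii)] $\mu_{N,\D}$ admits a frame measure.
\item[(iii)] There are no exact overlaps, and for some $c>0$,
\begin{equation}\label{gap}
\En(f)\ge c\,\|f-\widehat f(0)\|^2,\quad\forall f\in L^2(\mu).
\end{equation}
\item[(iv)] $(N,\D)$ is a product-form frame pair.
\end{enumerate}
Moreover, there is an algorithm which decides from $N$ and $\D$ whether these conditions hold.
\end{theorem}

\subsection{Pointed triples.} The theorem allows us to drop almost all of the orthogonality in a Hadamard triple.

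\begin{Def}
Let $\A,\LL\subset\Z$ be finite with $0\in\LL$. We call $(N,\A,\LL)$ a {\it pointed triple} if the matrix $(e(a\ell/N))_{a\in\A,\ell\in\LL}$ has rank $\#\A$, and its column $\ell=0$ is orthogonal to every other column.
\end{Def}

\begin{theorem}\label{thm_pointed}
Let $\D=\bigcup_{a\in\A}(a+N\B_a)$, where all $\B_a\subset\Z$ have the same cardinality. Suppose that $(N,\A\oplus\B_a,\LL)$ is a pointed triple for every $a\in\A$, with the same $\LL$. Then $\mu_{N,\D}$ admits a Fourier frame. In particular, this is so whenever $(N,\D,\LL)$ is a pointed triple.
\end{theorem}

For the opposite direction, let $\ZZ^*=\{z\in\ZZ:M(N^iz)\ne0\text{ for all }i\ge1\}$.

\begin{theorem}\label{thm_nec}
If $\D$ is normalized and $\mu_{N,\D}$ admits a frame measure, then every function $\varphi$ on $\D$ with $\widehat\varphi=0$ on $\ZZ^*$ is constant. In particular $\#\ZZ^*\ge q-1$.
\end{theorem}

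When $N\ZZ^*\subset\Z$, these two theorems match: a frame exists exactly when $(N,\D,\{0\}\cup N\ZZ^*)$ is pointed. For $\D=\{0,\dots,q-1\}$, the inequality $\#\ZZ^*\ge q-1$ says that $q$ divides $N$.

\subsection{Frames versus orthonormal bases.}

\begin{theorem}\label{thm_ex}
{\rm(i)} If $N$ is a prime power, then $\mu_{N,\D}$ admits a Fourier frame if and only if it is spectral.

{\rm(ii)} The measure of Example \ref{ex30} admits a Fourier frame, but it has no frame measure with $A=B$. In particular, it is not spectral.
\end{theorem}

Section 3 contains some reductions and the plan of the proof. In Section 4 we establish the finite level identities and an operator condition for the existence of frames. Sections 5, 6 and 7 prove Theorems \ref{main} and \ref{thm_nec}. Section 8 is devoted to Theorems \ref{thm_pointed} and \ref{thm_ex}.

\section{Preliminaries}

The letter $C$ denotes constants depending only on $N$, $\D$, $r$ and, once it is assumed, the constant in \eqref{gap}.

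\subsection{Preliminary reduction.}\label{red}
(1) Statements (i) and (ii) of Theorem \ref{main} are equivalent. Indeed, Freeman and Speegle \cite{FS} proved that if a bounded measurable family $(v_t)$ in a separable Hilbert space is a continuous frame for a $\sigma$-finite measure, then some sequence $(v_{t_j})$ is a frame. A frame measure is locally finite, as one sees by taking $f=e_t$ in \eqref{frame}. So their theorem applies to $v_t=e_t$. Since $\|e_t\|=1$, each frequency is repeated a bounded number of times, and the repetitions can be deleted.

\medskip

(2) Exact overlaps can be excluded by the uniformity argument of \cite{DL}. For $w\in\D_n$ let $K_w=(K+w)/N^n$.

\begin{Lem}\label{overlap}
If $\mu$ has a frame measure, there are no exact overlaps. If there are no exact overlaps, then $q\le N$, $\mu=H|_K$, distinct sets $K_w$, $w\in\D_n$, meet in null sets, and intervals of length $N^{-n}$ have $\mu$-measure at most $Cq^{-n}$.
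\end{Lem}

\begin{proof}
Let $k(w)$ be the number of digit strings representing $w\in\D_n$, and let $\mu_w$ be the image of $\mu$ under $x\mapsto(x+w)/N^n$. As $\mu=q^{-n}\sum_wk(w)\mu_w$, we have $\mu_w=f_w\mu$ with $0\le f_w\le q^n/k(w)$. Hence $\|f_w\|^2\le q^n/k(w)$. At most $C$ strings represent an integer $\le\Delta$, so $\mu(K_0)\le Cq^{-n}$ and $\|f_0\|^2\ge q^n/C$. Since $|\widehat{f_w}|=|\widehat{f_0}|$, \eqref{frame} gives $k(w)\le CB/A$ for all $n$ and $w$. One exact overlap, concatenated $m$ times, would give $k(w)\ge2^m$.

Now suppose that there are no exact overlaps. Then $q^n\le\Delta N^n+1$, so $q\le N$. An interval of length $N^{-n}$ meets at most $\Delta+2$ of the $K_w$, which gives the bound on $\mu$. By the mass distribution principle and the natural coverings, the Hausdorff measure of $K$ is positive and finite. Since $\sum_wH(K_w)=H(K)$, the intersections are null. Thus $H|_K$ satisfies the invariance equation of $\mu$.
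\end{proof}

(3) From now on we assume that there are no exact overlaps. The digits $d_1,d_2,\dots$ of $x\in K$ are then defined almost everywhere. For $f\in L^2(\mu)$ and $y\in[0,1)$, put
$$
f_{j,y}(b)=f\big((y+b)/N^j\big),\quad b\in\Z .
$$
This function lives on $\C(y)+\D_j$, and the sum is direct for $H$-a.e.\ $y$ by Lemma \ref{overlap}. From $NK=\D+K$ we get $\C((y+l)/N)=\C(y)_l$, which proves \eqref{pf}. All integrals in $y$ are over $[0,1)$. The scaling of $H$ gives
\begin{equation}\label{scaling}
\|f\|^2=q^{-j}\int\|f_{j,y}\|^2dH,\qquad \frac1q\sum_{l=0}^{N-1}\int F\Big(\frac{y+l}N\Big)dH(y)=\int F\,dH .
\end{equation}
Let
$$
U_jf(x)=q^{-j}\sum_{w\in\D_j}f\big((x+w)/N^j\big),\quad x\in K,\qquad V_j=U_j^*,\qquad P_j=V_jU_j .
$$
Then $V_j$ is the isometry given by composition with the $j$-fold digit shift, and $P_j$ is the conditional expectation on $(d_i)_{i>j}$. So $P_jf\to\widehat f(0)$ in norm. We also have
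\begin{equation}\label{UV}
\widehat{U_jf}(k)=\widehat f(N^jk)\ \ (k\in\Z),\qquad \widehat{V_jf}(t)=\widehat f(t/N^j)\prod_{i=1}^jM(t/N^i).
\end{equation}
Let $W_n$ be the space of functions of $d_1,\dots,d_n$. The union of the $W_n$ is dense.

\subsection{Strategy of the proof of Theorem \ref{main}.}
A Parseval identity splits $\|f\|^2$ into forms attached to arithmetic progressions. Assuming \eqref{gap}, we proceed in three steps.
\begin{enumerate}
\item We exchange such forms for comparable ones carried by shifted zeros of $\widehat\mu$, at the cost of a finite rank error.
\item An average equi-positivity lets us make the new form as small as we wish on $W_n$, with comparison constants that do not deteriorate.
\item We add up a sparse sequence of these forms to obtain a frame measure.
\end{enumerate}
For the converse, we test a frame measure on functions of a distant block of digits.

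\section{Finite level identities and a sufficient condition}

\subsection{Finite level identities.} Let $\overline K=\{y\in[0,1):\C(y)\ne\emptyset\}$, so that $H(\overline K)\le1$. The {\it folding} $\Pi:L^2(\mu)\to L^2(\overline K,H)$ is $\Pi f(y)=\sum_kf(y+k)$. For $j\ge0$ and $t\in\R$, define
\begin{equation}\label{G}
G_j(t;f)=\|\Pi U_j(fe_{-t})\|^2=q^{-2j}\int\big|\widehat{f_{j,y}}(t/N^j)\big|^2dH(y).
\end{equation}
We write $G_j(t)$ for this quadratic form. It has period $N^j$ in $t$. Part (iii) below is our version of \cite[Lemmas 4.1 and 4.2]{AL}.

\begin{Lem}\label{lemG}
{\rm(i)} The Fourier coefficients of the measure $\Pi U_j(fe_{-t})\,H$ on $\R/\Z$ are $\widehat f(t+N^jk)$, $k\in\Z$. Hence $G_j(t;f)$ depends only on these numbers, and
$$
|\widehat f(t)|^2\le G_j(t;f)\le C\|U_j(fe_{-t})\|^2 .
$$

{\rm(ii)} There is $f'\in L^2(\mu)$ with $\widehat{f'}=\widehat f$ on $t+N^j\Z$ and $\|f'\|^2=G_j(t;f)$.

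{\rm(iii)} For any integer $J>\Delta$,
\begin{equation}\label{parseval}
\|f\|^2=\frac1J\sum_{l=0}^{J-1}G_0(l/J;f),\qquad G_j(t)=\frac qN\sum_{l=0}^{N-1}G_{j+1}(t+lN^j).
\end{equation}
\end{Lem}

\begin{proof}
(i) follows from \eqref{UV}, the Cauchy--Schwarz inequality and $\#\C(y)\le\Delta+1$.

(ii) Let $v=\Pi U_j(fe_{-t})$. Put $u(y+\min\C(y))=v(y)$, and $u=0$ elsewhere. Then $\Pi u=v$ and $\|u\|=\|v\|$. Take $f'=e_tV_ju$.

(iii) The first identity is Parseval's identity on $\Z/J\Z$ for each $f_{0,y}$. For the second, let $\varphi=f_{j+1,y}$, so that $\varphi_a=f_{j,(y+a)/N}$. With $s=t/N^j$,
$$
\sum_{l=0}^{N-1}\Big|\widehat\varphi\Big(\frac{s+l}N\Big)\Big|^2=\sum_{l=0}^{N-1}\Big|\sum_{a=0}^{N-1}e\Big(-\frac{a(s+l)}N\Big)\widehat{\varphi_a}(s)\Big|^2=N\sum_{a=0}^{N-1}|\widehat{\varphi_a}(s)|^2 .
$$
Integrate in $y$ and use \eqref{scaling}.
\end{proof}

Put $h_i=\sum_{z\in\ZZ}G_i(N^iz)$ for $i\ge1$, so that $\En=\sum_{i\ge1}h_i$.

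\begin{Lem}\label{lemh}
{\rm(i)} $h_i(V_jf)=0$ for $i\le j$, and $h_i(V_jf)\le h_{i-j}(f)$ for $i>j$.

{\rm(ii)} $h_i(f)=h_{i-j}(U_jf)=h_i(P_jf)$ for $i\ge j+r$.

{\rm(iii)} $\En(f)\le C\|f\|^2$, and $\En$ is unchanged when a constant is added to $f$.
\end{Lem}

\begin{proof}
We use \eqref{UV} and Lemma \ref{lemG}(i). On $N^i(z+\Z)$, the product in \eqref{UV} vanishes if $i\le j$, and is a constant of modulus at most $1$ if $i>j$. This gives (i). If $i\ge j+r$, then $N^i(z+\Z)\subset N^j\Z$, which gives (ii). With $i'=\max(i-r,0)$, these two facts yield
$$
h_i(f)=h_i(P_{i'}f-P_if)\le C\big(\|P_{i'}f\|^2-\|P_if\|^2\big).
$$
Summing over $i$ proves the bound in (iii), and $\En(1)=0$ by (i).
\end{proof}

\subsection{Sampling a progression.} We identify bounded quadratic forms with operators. Let $\SS_b$ be the set of finite sums $S(f)=\sum_tc_t|\widehat f(t)|^2$ with $c_t\ge0$ and $S\le bI$. This set is convex, so its weak and strong operator closures agree. We denote the closure by $\overline\SS_b$. The next lemma is a form of Strichartz's Fourier asymptotics \cite{S90}.

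\begin{Lem}\label{sample}
There are $a_0,b_0>0$ with the following property. If $T\le bI$ is a countable non-negative combination of the forms $G_j(t)$, then there is $\widetilde T\in\overline\SS_{b_0b}$ with $a_0T\le\widetilde T\le b_0T$.
\end{Lem}

\begin{proof}
Regard $\overline K$ as a subset of $\R/\Z$, and let
$$
\kappa_n(x)=\Big(\frac qN\Big)^n\sum_{|k|<N^n}\Big(1-\frac{|k|}{N^n}\Big)e(kx).
$$
For $|x|\le\frac12$ we have $0\le\kappa_n(x)\le Cq^n(1+N^n|x|)^{-2}$. For $|x|\le\frac12N^{-n}$ we have $\kappa_n(x)\ge4q^n/\pi^2$. An arc of length $N^{-n}$ meets $\overline K$ in measure at most $Cq^{-n}$. If it is centred on $\overline K$, it contains the image of some $K_w$ of level $n+O(1)$, so this measure is at least $q^{-n}/C$. Hence
$$
\rho_n(x)=\int_{\overline K}\kappa_n(x-y)\,dH(y)\in[a_0,b_0],\quad x\in\overline K,
$$
for suitable $a_0,b_0>0$. Let $\Sigma_n$ be the operator on $L^2(\overline K,H)$ with kernel $\kappa_n(x-y)$. By Schur's test, $0\le\Sigma_n\le b_0I$. For continuous $v$, we have $\Sigma_nv-\rho_nv\to0$ uniformly. So a weak limit point $\Sigma$ satisfies $a_0I\le\Sigma\le b_0I$.

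In each term of $T$, replace $\|v\|^2$ by $\langle\Sigma v,v\rangle$, where $v=\Pi U_j(fe_{-t})$. This defines $\widetilde T$. By Lemma \ref{lemG}(i), the same replacement with $\Sigma_n$ in finitely many terms, the others being dropped, gives elements of $\SS_{b_0b}$. Their weak closure contains $\widetilde T$.
\end{proof}

\subsection{A sufficient condition.} We write $P_F$ for the orthogonal projection onto a subspace $F$. The following block construction is in the spirit of \cite{NOU}.

\begin{Prop}\label{glue}
Suppose that there are $a,b>0$ with the following property. For each finite dimensional $E\subset L^2(\mu)$ and $\epsilon>0$, there are $T\in\overline\SS_b$ and a finite dimensional $F$ such that
$$
\|T^{1/2}P_E\|<\epsilon,\qquad T\ge a(I-P_F).
$$
Then $\mu$ has a frame measure.
\end{Prop}

\begin{proof}
Let $\epsilon_k=2^{-k-2}$ and $F_0=E_1=\{0\}$. Choose $T_1,F_1$ for $(E_1,\epsilon_1)$. We construct finite rank forms $S_k$ and increasing spaces $F_k$ with dense union such that
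\begin{equation}\label{block}
\|Q_kf\|\le a^{-1/2}\|S_k^{1/2}f\|+\epsilon_k\|f\|,\qquad Q_k=P_{F_{k+1}}-P_{F_k}.
\end{equation}
For $k=0$, approximate an orthonormal basis of $F_1$ by trigonometric polynomials. This gives $S_0\in\SS_{b'}$ for some $b'\ge b$.

Suppose that $T_k,F_k,E_k$ and $S_0,\dots,S_{k-1}$ have been chosen. Let $E_{k+1}$ be the sum of the ranges of $S_0,\dots,S_{k-1}$. Choose $T_{k+1},F_{k+1}$ for $(E_{k+1},\epsilon_{k+1})$, and enlarge $F_{k+1}$ to contain $F_k$ and $W_k$. Since $T_k\ge aQ_k$, we can write $Q_k=T_k^{1/2}Y$ with $\|Y\|\le a^{-1/2}$ and $Y$ of finite rank. The square root is strongly continuous on bounded sets of positive operators. So there is $S_k\in\SS_b$ with
$$
\|S_k^{1/2}P_{E_k}\|<\epsilon_k,\qquad\|(S_k^{1/2}-T_k^{1/2})Y\|<\epsilon_k .
$$
As $Q_k=Y^*T_k^{1/2}$, the second inequality gives \eqref{block}.

Summing \eqref{block} in $\ell^2$ yields $\frac12\|f\|\le a^{-1/2}(\sum_kS_k(f))^{1/2}$. On the other hand, $\|S_k^{1/2}S_i^{1/2}\|$ is at most $b'$ in general, and at most $\epsilon_k\sqrt{b'}$ for $i\le k-2$. By Schur's test, the operator matrix $(S_k^{1/2}S_i^{1/2})_{k,i}$ is bounded, and hence so is $\sum_kS_k$. The sum of the weights defining the $S_k$ is a frame measure.
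\end{proof}

\section{Construction of the frame}

Throughout this section we assume \eqref{gap}, and we prove (iii)$\Rightarrow$(ii) in Theorem \ref{main}.

\subsection{The exchange.} For $L\ge1$, define
$$
\GG_L=\sum_{\ell=0}^{L-1}G_\ell(0),\qquad \RR_L=G_0(0)+\sum_{\ell=0}^{L-1}\sum_{i\ge\ell+r}h_i .
$$
Both forms involve only progressions contained in $\Z$, so they are continuous functions of $\Pi f$.

\begin{Lem}\label{exchange}
With $C$ independent of $L$,
$$
\RR_L(f)\le C\GG_L(f),\qquad \GG_L(f)\le C\RR_L(f)+CL|\widehat f(0)|^2 .
$$
Moreover, if $\widehat f(0)\ne0$, then $\RR_L(f)/\GG_L(f)\to0$ as $L\to\infty$.
\end{Lem}

\begin{proof}
The sum $\sum_{i\ge\ell+r}h_i(f)$ depends only on the restriction of $\widehat f$ to $N^\ell\Z$. By Lemmas \ref{lemG}(ii) and \ref{lemh}(iii), it is at most $CG_\ell(0;f)$. This proves the first inequality.

For the second, Lemma \ref{lemG}(ii) lets us assume that $\|f\|^2=G_0(0;f)$. Put $u_\ell=\|P_\ell f\|^2-|\widehat f(0)|^2$, a decreasing non-negative sequence. Apply \eqref{gap} to $P_\ell f$ and use Lemma \ref{lemh}. The terms with $i\le\ell$ vanish. For $\ell<i<\ell+r$ we have $h_i(P_\ell f)=h_i(P_\ell f-P_if)\le C(u_\ell-u_{\ell+r})$. Hence
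$$
c\,u_\ell\le\sum_{i\ge\ell+r}h_i(f)+C(u_\ell-u_{\ell+r}).
$$
The last terms telescope, so $\sum_{\ell<L}u_\ell\le C\RR_L(f)$. It remains to note that $G_\ell(0;f)\le C(u_\ell+|\widehat f(0)|^2)$.

Finally, $\RR_L(f)=o(L)$ because $\sum_ih_i(f)$ converges, while $\GG_L(f)\ge L|\widehat f(0)|^2$.
\end{proof}

\subsection{Average equi-positivity.} The next lemma plays the role of the average equi-positive condition of \cite{AL}. As in that paper, the difficulty is that $\Pi e_{-s}$ vanishes at the common zeros of the fibres, so the estimate must be relative to its size.

\begin{Lem}\label{equi}
For every $\epsilon>0$ there is $L_0$ with the following property. For each $s\in\R$ there are $s'\in s+\Z$ and $L\le L_0$ such that $\RR_L(e_{-s'})\le\epsilon\,\GG_L(e_{-s'})$.
\end{Lem}

\begin{proof}
We may take $s\in[0,1]$. We have $\Pi e_{-s}(y)=e(-sy)\sum_{k\in\C(y)}e(-sk)$. The last sum belongs to the finite dimensional space of functions of $\C(y)$. Hence each $\Pi e_{-s}$ is a scalar multiple of an element of one compact set $\Gamma$ of unit vectors in $L^2(\overline K,H)$.

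For $v\in\Gamma$, some Fourier coefficient of $vH$ is non-zero, say the $k$-th. Regard $\RR_L$ and $\GG_L$ as functions of the folding. By Lemma \ref{exchange}, $\RR_L(ve_{-k})<\epsilon\,\GG_L(ve_{-k})$ for some $L$. This is an open condition on $v$, so finitely many pairs $(k,L)$ suffice for all of $\Gamma$. Take $s'=s+k$.
\end{proof}

\subsection{Conclusion of the proof.} Fix $n$ and $\epsilon>0$. Take $L_0$ from Lemma \ref{equi}, and put $\theta=(q/N)^{L_0}/L_0$.

Consider a form $G_j(t)$ with $j\ge n$. After changing $t$ by a multiple of $N^j$, we may assume that $s'=t/N^j$ satisfies Lemma \ref{equi} with some $L\le L_0$. Define
$$
\GG'(f)=\GG_L\big(U_j(fe_{-t})\big)=\sum_{\ell<L}G_{j+\ell}(t;f),\qquad\RR'(f)=\RR_L\big(U_j(fe_{-t})\big).
$$
By Lemma \ref{lemG}(i), $\RR'$ is a countable non-negative combination of forms $G_i(t')$. For $f\in W_n$, the function $U_j(fe_{-t})$ is a constant multiple of $e_{-s'}$. So Lemmas \ref{exchange} and \ref{equi} give
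\begin{equation}\label{local}
\RR'\le C\GG',\qquad\GG'(f)\le C\RR'(f)+CL|\widehat f(t)|^2,\qquad\RR'\le\epsilon\,\GG'\ \text{ on }W_n .
\end{equation}

By \eqref{parseval}, for each $\ell<L$ the form $G_j(t)$ equals $(q/N)^\ell G_{j+\ell}(t)$ plus other forms of level $j+\ell$ with positive coefficients. Average over $\ell$. It follows that $G_j(t)-\theta\GG'$ is a finite non-negative combination of forms of level at least $j$. It is at most $(1-\theta)G_j(t)$, since $\GG'\ge G_j(t)$.

By \eqref{parseval} again, $I$ is a finite non-negative combination of forms of level $n$. Split each term as above, then split each term of the remainder, and so on. After finitely many rounds,
$$
I=\sum_\alpha c_\alpha\GG'_\alpha+T_0,\qquad T_0\le\epsilon I,
$$
where the sum is finite, $c_\alpha\ge0$, and $T_0$ is a finite non-negative combination of forms $G_j(t)$. Put $T=\sum_\alpha c_\alpha\RR'_\alpha+T_0$. By \eqref{local},
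$$
T\le CI,\qquad I\le CT+(\text{finite rank}),\qquad T(f)\le2\epsilon\|f\|^2\ \text{ on }W_n .
$$
The constant $C$ does not depend on $n$ or $\epsilon$.

Lemma \ref{sample} now gives $\widetilde T\in\overline\SS_b$ with $\widetilde T\ge2aI-(\text{finite rank})$ and $\widetilde T(f)\le2b_0\epsilon\|f\|^2$ on $W_n$. Here $a,b>0$ do not depend on $n$ or $\epsilon$. The spectral subspace $F$ of $\widetilde T$ for $[0,a]$ is finite dimensional, and $\widetilde T\ge a(I-P_F)$. Any finite dimensional $E$ is arbitrarily close to a subspace of some $W_n$, and $\|\widetilde T\|\le b$. So Proposition \ref{glue} applies, and $\mu$ has a frame measure. \qed

\section{Necessity}

Let $\nu$ be a frame measure with bounds $A,B$. The finite measure $|\widehat\mu|^2\nu$, and its behaviour under division by powers of $N$, is also the basic object in \cite{FSW,FW}; compare \cite{DLT}. We follow it along blocks of digits of every length.

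Let $\nu_n$ be the image of $\prod_{i=1}^n|M(t/N^i)|^2\,d\nu(t)$ under $t\mapsto t/N^n$. By \eqref{UV}, $\nu_n$ is a frame measure with the same bounds. We identify $f\in W_\ell$ with a function on $\D_\ell$, and put $Q_f(s)=q^{-\ell}\sum_wf(w)e(-ws)$. Then $\widehat f(t)=Q_f(t/N^\ell)\widehat\mu(t/N^\ell)$.

For $m\ge\ell\ge0$, let $\tau_{m,\ell}$ be the image of $|\widehat\mu(t/N^\ell)|^2d\nu_{m-\ell}(t)$ under $t\mapsto t/N^\ell\bmod1$. Then
\begin{equation}\label{tau}
A\|f\|^2\le\int|Q_f|^2d\tau_{m,\ell}\le B\|f\|^2\quad(f\in W_\ell),\qquad\tau_{m,\ell}=|M(N^\ell s)|^2\tau_{m,\ell+1}\quad(m>\ell).
\end{equation}
Taking $f=1_{K_0}$ shows that $\tau_{m,\ell}$ has mass at most $Bq^\ell$. Along a subsequence of $m$, we thus have weak limits $\tau_{m,\ell}\to\tau_\ell$ for all $\ell$, and these again satisfy \eqref{tau}. Since $\tau_{m,0}$ is the image of $|\widehat\mu|^2\nu$ under $t\mapsto t/N^m$, we get $\tau_0=(\int|\widehat\mu|^2d\nu)\,\delta_0$.

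\begin{Lem}\label{atoms}
The measure $\tau_\ell$ is finitely supported. If $s\ne0$ is one of its atoms, then $N^is\bmod1\in\ZZ$ for some $0\le i<\ell$. The non-zero atoms of $\tau_1$ lie in $\ZZ^*$.
\end{Lem}

\begin{proof}
We have $\tau_0=\prod_{i<\ell}|M(N^is)|^2\tau_\ell$. So $\tau_\ell$ is carried by $0$ and the finitely many zeros of this product. Testing \eqref{tau} with $f(w)=e(ws)$ shows that every atom of every $\tau_k$ has mass at most $B$. Therefore
$$
\tau_\ell(\{s\})\le B\prod_{i\ge\ell}|M(N^is)|^2 .
$$
If $s$ is an atom, no factor vanishes and $|M(N^is)|\to1$. With $\gamma=\gcd\D$, this means that $\gamma N^is\to0$ in $\R/\Z$. Multiplication by $N$ expands distances near $0$, so $\gamma N^is\in\Z$ for large $i$. As $\gamma$ divides a power of $N$, we conclude that $s\in\Z[1/N]$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm_nec}.} There are no exact overlaps by Lemma \ref{overlap}. Let $f$ be $\varphi$ minus its mean. Then $Q_f$ vanishes on $\ZZ^*\cup\{0\}$, which carries $\tau_1$. By \eqref{tau}, $f=0$. \qed

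\medskip

\noindent{\it Proof of {\rm(ii)$\Rightarrow$(iii)} in Theorem \ref{main}.} By Lemma \ref{lemh}(iii) and density, it suffices to prove \eqref{gap} for $f\in W_\ell$ with $\widehat f(0)=0$. For $\eta>0$, let $O_{j,z}$ be the open $\eta$-neighbourhood of $N^j(z+\Z)$, where $1\le j\le\ell$ and $z\in\ZZ$. By Lemma \ref{atoms} and $Q_f(0)=0$, the integral of $|\widehat f|^2\,d\nu_{m-\ell}$ over the complement of $\bigcup O_{j,z}$ tends to $0$ along our subsequence.

Fix $(j,z)$ and put $t_0=N^jz$. Take $f'$ from Lemma \ref{lemG}(ii) for the progression $t_0+N^j\Z$, and let $u=(f-f')e_{-t_0}$. Let $u_b$ be the restriction of $u$ to $[b/N^j,(b+1)/N^j)$; only finitely many $u_b$ are non-zero. Since $\Pi U_ju=0$, the translates $u_b(\cdot+b/N^j)$ add up to zero $H$-a.e. Hence
$$
\widehat u(t)=\sum_b\big(1-e(bt/N^j)\big)\widehat{u_b}(t).
$$
The coefficients are $O(\eta)$ when $t+t_0\in O_{j,z}$. The upper frame bound for $\nu_{m-\ell}$, applied to $f'$ and to each $u_be_{t_0}$, gives
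$$
\int_{O_{j,z}}|\widehat f|^2d\nu_{m-\ell}\le2B\,G_j(N^jz;f)+O(\eta^2),
$$
uniformly in $m$. Sum over $(j,z)$, let $m\to\infty$ along the subsequence, and then let $\eta\to0$. We obtain $A\|f\|^2\le2B\,\En(f)$. \qed

\section{The finite criterion}

We now prove (iii)$\Leftrightarrow$(iv). The forms $X_\C$ act as a storage function in the sense of Willems \cite{Wi}. Call a form {\it fibred} if it can be written as
$$
X(f)=\int X_{\C(y)}(f_{r-1,y})\,dH(y)
$$
with Hermitian forms $X_\C$, $\C\in\F$. Each $\C\in\F$ occurs with positive measure, so inequalities between such forms can be read fibre by fibre. The form $\|f\|^2$ is fibred. By \eqref{G} and \eqref{parseval}, so are the $h_i$ with $i<r$.

If $\varphi=f_{r,y}$, then $\varphi_l=f_{r-1,(y+l)/N}$ and $\varphi^\flat=(U_1f)_{r-1,y}$. Put
$$
\Lambda(f)=q^{2r}h_r(f)-cq^r\big(\|f\|^2-\|U_1f\|^2\big).
$$
By \eqref{scaling} and \eqref{G}, the two conditions of Definition \ref{pair} are equivalent to
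\begin{equation}\label{storage}
X(V_{r-1}f)\le0,\qquad X(U_1f)\le X(f)+\Lambda(f),\qquad\forall f\in L^2(\mu).
\end{equation}

\noindent{\bf Step 1: (iv)$\Rightarrow$(iii).} Let $\widehat f(0)=0$. Apply the second inequality of \eqref{storage} to $U_jV_{r-1}f$, and sum over $j\ge0$. These functions tend to $0$ in norm. Using Lemma \ref{lemh}, we get
$$
cq^r\|f\|^2\le X(V_{r-1}f)+q^{2r}\sum_{j\ge0}h_{j+r}(V_{r-1}f)\le q^{2r}\En(f).
$$

\noindent{\bf Step 2: (iii)$\Rightarrow$(iv).} Define $\Lambda$ with the constant $c$ of \eqref{gap}. For $m\ge0$, put
$$
J_m(f)=q^{2r}\sum_{i=1}^{m+r-1}h_i(f)-cq^r\big(\|f\|^2-\|U_mf\|^2\big),\qquad X_m(g)=\inf_{U_mf=g}J_m(f).
$$
By \eqref{gap} and Lemma \ref{lemh},
$$
J_m(f)\ge-q^{2r}\sum_{i\ge m+r}h_i(f)\ge-C\|U_mf\|^2,\qquad J_{m+1}(V_1f)\le J_m(f).
$$
Hence $-C\|g\|^2\le X_{m+1}(g)\le X_m(g)$. Moreover $J_{m+1}(f)=J_m(f)+\Lambda(U_mf)$, so
\begin{equation}\label{bellman}
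X_{m+1}(g)=\inf_{U_1f=g}\big(X_m(f)+\Lambda(f)\big).
\end{equation}

The form $X_0=q^{2r}\sum_{i<r}h_i$ is fibred. If $X_m$ is fibred, then \eqref{bellman} separates over $y$. For each $y$ we minimize a Hermitian form in $\varphi=f_{r,y}$, which depends only on $\C(y)$, subject to $\varphi^\flat=g_{r-1,y}$. This finite dimensional problem is bounded below, since $X_{m+1}(g)>-\infty$. So its value is a Hermitian form in $g_{r-1,y}$, and $X_{m+1}$ is fibred.

The $X_m$ therefore decrease to a fibred form $X$. The second inequality of \eqref{storage} follows from \eqref{bellman}. The first follows from $X\le X_0$ and Lemma \ref{lemh}(i).

\medskip

\noindent{\bf Step 3: the algorithm.} Consider the finite graph on the integers in $[-\Delta,\Delta]$ with an edge $k\to Nk+d-d'$ labelled $(d,d')$ for $d,d'\in\D$, whenever both ends lie in this interval. An exact overlap is a closed path at $0$ using some label with $d\ne d'$. This can be checked.

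If $x$ has digits $d_1,d_2,\dots$, then $x+k\in K$ exactly when there is an infinite path from $k$ whose first labels are $d_1,d_2,\dots$. Record, for every $k$, the set of vertices reached from $k$ after reading $d_1,\dots,d_n$. This is a finite Markov chain, and a set which becomes empty stays empty. The members of $\F$ are the sets of surviving $k$ in its reachable closed communicating classes. So $\F$ is computable.

The set $\ZZ$ is found by factoring $\sum_dx^d$. Finally, Definition \ref{pair} is a statement about finitely many real unknowns with algebraic coefficients, which is decidable by Tarski's theorem. This completes the proof of Theorem \ref{main}. \qed

\section{Pointed triples, prime power bases and some examples}

\subsection{Pointed triples.} To identify the fibres we use the function $g(s)=G_0(s;1)$. It is a non-negative trigonometric polynomial with
$$
\int_0^1g=1,\qquad g(0)=\int\#\{k\in\Z:x+k\in K\}\,d\mu(x).
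$$
By \eqref{parseval}, it solves
\begin{equation}\label{transfer}
g(s)=\frac qN\sum_{Ns'\equiv s\,(\mathrm{mod}\,1)}|M(s')|^2g(s').
\end{equation}
The next lemma follows the maximum principle method of Gr\"ochenig and Haas \cite{GH}.

\begin{Lem}\label{unique}
If $\D$ is normalized, any two non-zero non-negative trigonometric polynomials solving \eqref{transfer} are proportional.
\end{Lem}

\begin{proof}
Let $g_1,g_2$ be such solutions, and put
$$
g_3=g_1+g_2,\qquad\phi=g_1/g_3,\qquad p(s)=\frac qN|M(s)|^2\frac{g_3(s)}{g_3(Ns)} .
$$
The last two functions are bounded quotients of trigonometric polynomials, so they are real analytic. They satisfy $\sum_{Ns'\equiv s}p(s')=1$ and $\phi(s)=\sum_{Ns'\equiv s}p(s')\phi(s')$.

Suppose that $\phi$ is not constant. Its set of maximum points is then finite. Each of them has a preimage with $p>0$, and all such preimages are maximum points. By counting, the set is a union of cycles on which $p=1$.

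Let $s$ lie on such a cycle, of length $n$, and let $k$ be the order of vanishing of $g_3$ at $s$. Multiplying $p$ along the cycle gives
$$
1=(q/N)^nN^{-nk}\prod_{i<n}|M(N^is)|^2 .
$$
Hence $|M(s)|=1$, so $s\in\Z[1/N]$. As $s$ is periodic, $s=0$. The same argument applies to the minimum points, which is a contradiction.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm_pointed}.} We first normalize as in \cite[Section 3]{AL}. Moving $N\min\B_a$ into $a$ and translating $\A$, we may assume that $\min\B_a=0=\min\A$. Dividing all digits by $\gcd(\A\cup\bigcup\B_a)$ and multiplying $\LL$ by it, we may assume that this gcd is $1$. The hypothesis is preserved, and now $\gcd\D$ divides $N$.

Let $n=\#\A$ and $m=\#\B_a$. By the rank condition, each $\A\oplus\B_a$ lies in distinct residue classes modulo $N$. So the digits of an element of $\D_k$ can be read off successively from the lowest one, and there are no exact overlaps. The same fact, with Parseval's identity on $\Z/N\Z$, gives the identity of \cite[Lemma 4.1]{AL}:
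$$
\frac qN\sum_{Ns'\equiv s}|M(s')|^2|M_{\B_a}(s')|^2=\frac1n\sum_{a'\in\A}|M_{\B_{a'}}(s)|^2,\qquad a\in\A .
$$
Thus $\frac mn\sum_a|M_{\B_a}|^2$ solves \eqref{transfer} and has integral $1$. By Lemma \ref{unique} it equals $g$, so $g(0)=m$.

Write $d_i=a_i+Nb_i$ with $b_i\in\B_{a_i}$, so that
$$
x=b_1+\sum_{i\ge1}(a_i+b_{i+1})N^{-i}.
$$
Varying $b_1$ gives $m$ points of $K\cap(x+\Z)$. As $g(0)=m$, there are almost surely no others. Let $\mathbb E_j$ be the conditional expectation on $(a_{j+1},d_{j+2},d_{j+3},\dots)$. It follows that
$$
G_j(t;f)=m\|\mathbb E_j(fe_{-t})\|^2 .
$$

Let $j\ge1$ and $\ell\in\LL\setminus\{0\}$. Up to a unimodular factor which is measurable for $\mathbb E_j$, the function $e(N^{j-1}\ell x)$ equals $e(\ell(a_j+b_{j+1})/N)$. Conditionally on $(a_{j+1},d_{j+2},\dots)$, the sum $a_j+b_{j+1}$ is uniform on $\A\oplus\B_{a_{j+1}}$. Since the triples are pointed,
\begin{equation}\label{mart}
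\sum_{\ell\in\LL\setminus\{0\}}G_j(N^{j-1}\ell;f)\ge c\,\|\mathbb E_{j-1}f-\mathbb E_jf\|^2 .
\end{equation}
Let $\LL_2=\{\ell\in\LL:M_\A(\ell/N)\ne0\}$. Each $(N,\B_a,\LL_2)$ is pointed, as one sees by using functions on $\A\oplus\B_a$ which do not depend on the first summand. So \eqref{mart} also holds for $j=0$, with $\LL_2$ in place of $\LL$ and $\mathbb E_{-1}=I$.

If $\ell\in\LL\setminus\LL_2$, then $M(\ell/N)=0$, so $G_j(N^{j-1}\ell)\le h_j$ for $j\ge1$. If $\ell\in\LL_2\setminus\{0\}$, then $M_{\B_a}(\ell/N)=0$ for all $a$. Hence $M(z)=0$ whenever $Nz\equiv\ell/N$, and \eqref{parseval} gives $G_j(N^{j-1}\ell)\le h_{j+1}$ for $j\ge0$. Summing \eqref{mart} over $j\ge0$ now yields \eqref{gap}, and Theorem \ref{main} applies. \qed

\subsection{Prime power bases.} We use the following case of \cite[Theorem 2.4]{AL}. Let $\D^{(0)}=\E_0$ and
$$
\D^{(j)}=\bigcup_{d\in\D^{(j-1)}}\big(d+N^j\E_j(d)\big),\qquad1\le j\le k.
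$$
Suppose that there are sets $\LL_0,\dots,\LL_k$ such that $(N,\bigoplus_{j\in J}\E_j(d_j),\bigoplus_{j\in J}\LL_j)$ is a Hadamard triple for every non-empty $J\subset\{0,\dots,k\}$ and all choices of the $d_j$. Then $\mu_{N,\D^{(k)}}$ is spectral.

\medskip

\noindent{\it Proof of Theorem \ref{thm_ex}{\rm(i)}.} Let $N=p^\alpha$, let $\D$ be normalized, and suppose that $\mu$ has a Fourier frame. Write $\Phi_s$ for the cyclotomic polynomials. Let $S$ be the set of $i\ge1$ such that $\Phi_{p^i}$ divides $\sum_dx^d$. Thus $i\in S$ when $\D$ divides each class modulo $p^{i-1}$ equally among its $p$ subclasses. Let $S^*$ consist of the least element of $S$ in each residue class modulo $\alpha$ that meets $S$. Then $\ZZ^*$ consists of the points of order $p^i$ with $i\in S^*$.

We select residue classes modulo $p^i$ for $i=1,2,\dots$, starting from the class $\Z$. Inside each class already selected, take all $p$ subclasses if $i\in S^*$, and otherwise take one subclass which meets $\D$. All selected classes meet $\D$. Stop at $i=\max S$, and pick one element of $\D$ from each class. We get a set $\D'\subset\D$ with $p^{\#S^*}$ elements whose indicator has Fourier transform zero on $\ZZ^*$. By Theorem \ref{thm_nec}, $\D'=\D$. Since $p^{\#S}$ divides $q$, we have $S=S^*$.

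Hence the tree of residues of $\D$ modulo powers of $p$ branches fully at the levels $i\in S$ and nowhere else. These levels are distinct modulo $\alpha$. Let $\D^{(j)}\subset\D$ be a set of representatives of $\D$ modulo $N^{j+1}$, and take $k$ with $\D^{(k)}=\D$. This defines sets $\E_j(d)$ as above, whose trees branch exactly at the levels in $S_j=(S-\alpha j)\cap[1,\alpha]$. The $S_j$ are disjoint. Put
$$
\LL_j=\Big\{\sum_{i\in S_j}\epsilon_iN/p^i:0\le\epsilon_i<p\Big\}.
$$
For distinct $\ell,\ell'\in\bigoplus_{j\in J}\LL_j$, the number $(\ell-\ell')/N$ has order $p^i$ for some $i\in S_j$ with $j\in J$. So it is a zero of $M_{\E_j(d_j)}$. The cardinalities agree, and the required triples are Hadamard. Hence $\mu$ is spectral. The converse is trivial. \qed

\subsection{Examples.}
\noindent{\it Proof of Theorem \ref{thm_ex}{\rm(ii)}.} Let $\LL$ consist of $0$ and the units modulo $30$. The numbers $\zeta^5,\zeta^{25}$ span $\Q(e(1/3))$ over $\Q$, and $\zeta^6,\zeta^{12},\zeta^{18},\zeta^{24}$ span $\Q(e(1/5))$. These fields meet in $\Q$. So up to scalars, the relation in Example \ref{ex30} is the only rational one among the $\zeta^d$, $d\in\D$. Divisibility by $\Phi_{30}$ is a linear condition defined over $\Q$. Hence every complex polynomial supported on $\D$ and divisible by $\Phi_{30}$ has equal coefficients. So $(30,\D,\LL)$ is pointed, and Theorem \ref{thm_pointed} gives a Fourier frame.

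Next, we have the factorization
$$
1+x+x^7+x^{13}+x^{19}+x^{20}=\Phi_8(x)\,\Phi_{30}(x)\,(1+x^3-x^4+x^5+x^8).
$$
The last factor is $x^4(u^4-4u^2+u+1)$ with $u=x+x^{-1}$. This quartic is irreducible over $\Q$ and has a root $u<-2$. So the last factor vanishes at no root of unity. Thus $\ZZ$ consists of the points of order $8$ and $30$, and $\operatorname{Re}e(20z)\le-\frac12$ on $\ZZ$.

Suppose that there is a frame measure with $A=B=1$. Then $\tau_1(\{0\})=\tau_0(\{0\})=1$. By \eqref{tau}, $\tau_1$ has total mass $6$ and $\int e(20s)\,d\tau_1=0$, since $20\in\D-\D$. By Lemma \ref{atoms}, however, the real part of this integral is at most $1-\frac52$. This is a contradiction. \qed

\begin{example}
The number of digits can be coprime to the base. Let $N=30$ and $\D=\{1,5,11,12,18,24,25\}$. A rational relation among the $\zeta^d$ has the form $\sum_{j=0}^4\beta_j\zeta^{6j}=0$, where $\beta_0,\beta_1\in\Q\zeta^5+\Q\zeta^{25}$ and $\beta_2,\beta_3,\beta_4\in\Q$. Since $\Phi_5$ is irreducible over $\Q(e(1/3))$, this holds exactly when all $\beta_j$ are equal, that is, when all seven coefficients are equal. As above, $\mu_{30,\D}$ has a Fourier frame.
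\end{example}

\section{Conclusion}

For equal weights and integer data on the line, the existence of a Fourier frame is governed by the $N$-adic zeros of $M_\D$ and the product-forms carried by the fibres of $K$. Two points distinguish the answer from the theory of spectral measures.
\begin{enumerate}
\item The zeros must control the functions of mean zero, but they need not be mutually orthogonal. The resulting loss is paid a bounded number of times, rather than once at each scale.
\item This extra freedom is of no use for prime power bases, but it produces new measures in base $30$.
\end{enumerate}
Our proof of necessity uses the fact that $M_\D$ has finitely many zeros modulo $1$. This fails for self-affine measures, which we have not treated. We also do not know whether the frames obtained here can be replaced by Riesz bases.

\begin{question}
Does the measure of Example \ref{ex30} admit a Riesz basis of exponentials? Is the existence of a Fourier frame decidable for integral self-affine measures on $\R^d$, $d\ge2$?
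\end{question}

\end{document}
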